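\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{qst}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title[The $K$-theory of finite chain rings]{The $K$-theory of finite chain rings in large degrees, and of $\Z/4$ in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

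\begin{document}

\begin{abstract}
We determine the odd $K$-groups of every finite chain ring $\cO_K/\varpi^n$, as abelian groups, up to an error of polynomial size in the degree. At most $[K:\Q_p]$ of their cyclic $p$-power summands grow exponentially, and the rates of growth are given by an explicit piecewise linear function of $n/e$ and the upper ramification breaks of $K/\Q_p$. Such summands exist if and only if $n/e>p/(p-1)$. The ring $\Z/4$ lies on this threshold, and we compute its $K$-groups exactly in every degree.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be an extension of $\Q_p$ of degree $d$, with ramification index $e$, residue field $\F_q$ and uniformizer $\varpi$, and let $R=\cO_K/\varpi^n$. Swan asked for the $K$-groups of such rings in 1972 \cite[Problem 20]{Ger}. For $n\le e$ the answer is due to Quillen \cite{Qui} and Hesselholt--Madsen \cite{HM}. For general $n$, Antieau--Krause--Nikolaus \cite{AKN} proved that when $i$ is large $K_{2i-2}(R)$ vanishes and the $p$-part of $K_{2i-1}(R)$ has order $q^{i(n-1)}$. This leaves the problem of decomposing $K_{2i-1}(R)$ into cyclic groups, on which we prove two theorems.
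\begin{enumerate}
\item For every $R$, we find the length of each cyclic $p$-power summand of $K_{2i-1}(R)$ to within $O(\log i)$. The answer is governed by the higher ramification of $K$.
\item For $R=\Z/4$, we find the groups themselves, for every $i$.
\end{enumerate}

\subsection{Large degrees}

Let $K^u$ be the subfield of $K$ fixed by the upper ramification group $\mathrm{Gal}(\overline{\Q}_p/\Q_p)^{u+}$. The \emph{breaks} of $K$ are the rational numbers $0=u_1\le\dots\le u_d$ with $\#\{a:u_a\le u\}=[K^u:\Q_p]$ for all $u\ge0$. They all vanish exactly when $K$ is tamely ramified. Put
\[\alpha(x)=\sum_{m\ge0}\frac{p-1}{p^{m+1}}\max\Big(0,\;x-m-\frac{p}{p-1}\Big).\]

\begin{thm}\label{thm:growth}
Write $K_{2i-1}(\cO_K/\varpi^n)\otimes\Z_p\cong\bigoplus_{a\ge1}\Z/p^{\ell_a(i)}$ with $\ell_1(i)\ge\ell_2(i)\ge\cdots\ge0$. Then, as $i\to\infty$,
\[\ell_a(i)=\alpha\Big(\frac ne-u_a\Big)\,i+O(\log i)\quad(1\le a\le d),\qquad\qquad \ell_{d+1}(i)=O(\log i).\]
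\end{thm}

Since $\alpha$ vanishes for $x\le p/(p-1)$ and increases strictly afterwards, we obtain:

\begin{cor}
If $n/e\le p/(p-1)$, the exponent of $K_{2i-1}(\cO_K/\varpi^n)\otimes\Z_p$ is bounded by a polynomial in $i$. Otherwise it grows exponentially, and the abstract groups $K_*(\cO_K/\varpi^n)$ determine $n/e$ and all breaks of $K$ smaller than $n/e-p/(p-1)$, with their multiplicities.
\end{cor}

\begin{cor}
The group $K_{2i-1}(\Z/p^n)\otimes\Z_p$ is the sum of a group of exponent $i^{O(1)}$ and a cyclic group of length
\[\Big(n-1-\frac{2(1-p^{1-n})}{p-1}\Big)\,i+O(\log i).\]
\end{cor}

\begin{exm}
The breaks of $\Q_2(\sqrt{-1})$ are $0,1$, and those of $\Q_2(\sqrt2)$ are $0,2$. So $K_{2i-1}(\Z[\sqrt{-1}]/16)$ has two large $2$-primary summands, of lengths about $5i/4$ and $i/2$. The group $K_{2i-1}(\Z[\sqrt2]/16)$ has the same order for large $i$, but only the first of these summands.
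\end{exm}

\subsection{The $K$-theory of $\Z/4$}

For $\Z/4$ the whole $2$-primary group lies in the error term of Theorem \ref{thm:growth}, and a different method is needed. Fix $i$ and put
\[d_{2k}=i-k,\qquad d_{2k+1}=i+k+1.\]
Let $C_i(a)$ be the abelian group with generators $g_a,\dots,g_{2i-1}$ and relations
\[2g_a=0,\qquad 2g_{j+1}=d_jg_j\quad(a\le j\le 2i-2).\]
Put $C_i=C_i(i)$. Let $C_i^+$ be obtained from $C_i$ by replacing each nonzero summand $\Z/2^c$ by $\Z/2^{c+2}$.

\begin{thm}\label{thm:Z4}
For $i\ge5$ we have $K_{2i-1}(\Z/4)\cong\Z/(2^i-1)\oplus T_i$, where $T_i$ is determined by
\begin{align*}
T_i&\cong C_i&&\text{if $i$ is odd or } i\equiv0\bmod 8,\\
T_i\oplus\Z/8&\cong C_{i/2}^+\oplus\Z/4&&\text{if } i\equiv2\bmod 8,\\
T_i\oplus\Z/2\oplus\Z/8&\cong C_i(i-2)\oplus\Z/4&&\text{if } i\equiv4\bmod 8,\\
T_i&\cong C_{i/2}^+\oplus\Z/2&&\text{if } i\equiv6\bmod 8.
\end{align*}
\end{thm}

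The other groups are known \cite{AKNann,AKN}: $K_1=K_2=\Z/2$, $K_3=\Z/24$, $K_5=\Z/56$, $K_7=\Z/2\oplus\Z/120$, and $K_{2i}=0$ for $i\ge2$.

\begin{rmk}
The summands of $C_i(a)$ can be read off from the sequence $1,v_2(d_a),1,\dots,v_2(d_{2i-2}),1$. A smallest entry $c$ contributes $\Z/2^c$. If it is at an end, delete it and its neighbor; otherwise replace it and its neighbors $b,b'$ by $b+b'-c$. Then repeat. This is Gaussian elimination for a bidiagonal matrix. For example, when $t\ge3$,
\[T_{2^t}\cong(\Z/2)^{3\cdot2^{t-3}}\oplus\bigoplus_{c=2}^{t-2}(\Z/2^{2c-1})^{2^{t-2-c}}\oplus\Z/2^{2t-1}.\]
In particular, the error term in Theorem \ref{thm:growth} cannot be improved in general.
\end{rmk}

\subsection{Comparison with earlier work}

Dennis--Stein \cite{DS} computed $K_2(R)$. Brun \cite{Brun} and Angeltveit \cite{Ang} computed $K_j(\Z/p^n)$ for $j\le 2p-2$, and Angeltveit found the ratio of the orders of consecutive groups. Hahn--Levy--Senger \cite{HLS} used crystallinity to compute the mod $p$ $K$-groups of $\Z/p^n$, for $p$ odd, in degrees up to about $2(p-1)p^{n-2}$. Krause--Senger \cite{KS} then found exactly which even groups vanish. Our results are integral, and concern the degrees beyond the reach of crystallinity.

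We start from the description of syntomic cohomology in \cite{AKN}, which builds on \cite{BMS,BS,LW}. There it leads to an algorithm for one group at a time. The cyclic decomposition of $K_*(\Z/4)$ is stated as unknown in \cite[\S3.1]{AKNann}, whose Figure 1 lists machine computations for $i\le16$. We quote that table for $i\le16$ with $i\not\equiv2\bmod4$, where it agrees with Theorem \ref{thm:Z4}. Our proof gives $i=6,10,14$ independently. It agrees with the table, except that the summand $\Z/128$ printed for $i=14$ should be $\Z/64$, as the order formula of \cite{AKN} also requires.

Several tools are borrowed. The description of ramification by connected components is due to Deligne \cite{Del} and Abbes--Saito \cite{AS}. Propagating estimates along Frobenius, and the left inverse $\Psi$ of Frobenius, go back to Dwork. The $\delta$-logarithm used in Lemma \ref{lem:inv} appears in \cite{APC}.

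\subsection{Questions}

Theorem \ref{thm:growth} does not describe the summands of polynomial size.

\begin{qst}
Do they admit a bidiagonal presentation for every $R$, as they do for $\Z/4$?
\end{qst}

\begin{qst}
For $X$ smooth and proper over $\cO_K$, are the large summands of $K_*(X_R)$ obtained by tensoring those of $K_*(R)$ with the de Rham cohomology of $X$?
\end{qst}

\subsection{Outline}

In Section \ref{sec:series} we represent classes in $K_{2i-1}(R)$ by power series. In Section \ref{sec:growth} we view these as nearly locally constant functions on a $p$-adic disc with holes, and prove Theorem \ref{thm:growth}. Section \ref{sec:ode} reduces the case of $\Z/4$ to a first order differential equation, which we solve in Section \ref{sec:compute}.

\section{Syntomic cohomology in terms of power series}\label{sec:series}

Fix $i\ge1$ and put $\cK=K_{2i-1}(R)\otimes\Z_p$. Let $v$ be the valuation with $v(p)=1$, let $W=W(\F_q)$ and $K_0=W[1/p]$, and let $E\in W[z]$ be the Eisenstein polynomial of $\varpi$, scaled so that $E(0)=p$. Extend Frobenius by $\varphi(z)=z^p$, and put
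\[E_m=\varphi^m(E),\qquad\Theta=\prod_{m\ge1}\frac{E_m}{p},\qquad Q_k=\prod_{m\ge1}E_m^{\fl{k/p^m}}.\]
We write $F^b$ for the power series of total order at least $b$. Spans and bases of lattices of power series are understood in the $F$-adic topology.

\begin{rec}[{\cite[\S\S2--4]{AKN}; see also \cite[\S2.1]{KS}}]\label{rec}
Let $\Delta_s$ be the $F$-completion of the $\delta$-ring
\[W[[z_0,\dots,z_s]]\Big\{\frac{z_0^{pn}}{E_1(z_0)},\ \frac{z_1^p-z_0^p}{E_1(z_0)},\ \dots,\ \frac{z_s^p-z_0^p}{E_1(z_0)}\Big\}.\]
Let $P_s=\Delta_s\{i\}$, and let $N_s\subset P_s$ be the $i$th step of the Nygaard filtration.
\begin{enumerate}
\item The complex $\Z_p(i)(R)$ is the totalization of the fiber of $\mathrm{can}-\varphi\colon N_\bullet\to P_\bullet$. It has $H^0=0$, and $H^1=\cK$ is finite. It is unchanged on passing to the subquotient $F^1/F^{ni}$.
\item The associated graded objects for $F$ are those of $\F_q[z]/z^n$. In particular $\mathrm{gr}\,\Delta_s$ is the divided power envelope of $(z_0^n,z_1-z_0,\dots,z_s-z_0)$, with its crystalline Nygaard filtration.
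\item The module $\Delta_s\{1\}$ is free on an element $\sigma$ with $\varphi(\sigma)=\sigma/E_1(z_0)$.
\end{enumerate}
\end{rec}

By (2), $\Delta_s$ embeds in $K_0[[z_0,\dots,z_s]]$. After this extension of scalars, $\sigma/\Theta(z_0)$ is an eigenvector of $\varphi$ with eigenvalue $1/p$. Such an eigenvector is determined by its constant term, so it is preserved by the cosimplicial maps. We use it to identify $P_s$ with $\Theta(z_0)^i\Delta_s$. The twisted Frobenius becomes $\varphi_i=p^{-i}\varphi$, and the first coboundary becomes
\[\partial f=f(z_1)-f(z_0).\]
We have $N_s=P_s\cap\varphi_i^{-1}(P_s)$, since this holds on associated gradeds. We omit the subscript $s=0$.

\begin{lem}\label{lem:basis}
The elements $z^j/Q_{\fl{j/n}}$, $j\ge0$, form a $W$-basis of $\Delta$.
\end{lem}

\begin{proof}
Put $x_m=z^{np^m}/Q_{p^m}$ for $m\ge1$. Then $\delta(x_m)=x_{m+1}(E_1^{p^m}-E_{m+1})/p$, and the last factor is a unit of $W[[z]]$. So all $x_m$ lie in $\Delta$, and their products with powers of $z$ give the stated elements. These have leading terms $z^j/\fl{j/n}!$ up to units, so Recollection \ref{rec}(2) applies.
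\end{proof}

\begin{prop}\label{prop:model}
There is an isomorphism
\[\cK\cong\{f\in P[1/p]:\ \partial f\in P_1,\ f-\varphi_if\in P\}/N.\]
If $\partial f\in P_1$, then $f'\in\Theta^i\big(\Delta+\sum_{m\ge1}\Delta\cdot z^{p^m-1}/E_m\big)$.
\end{prop}

\begin{proof}
We have $\cK=H^0(\Z_p(i)(R)\otimes\Q_p/\Z_p)$, and all $N_s,P_s$ are torsion-free. This gives the formula with the condition $\partial f\in N_1$. Given $f-\varphi_if\in P$, that condition is equivalent to $\partial f\in P_1$, and also to $\varphi_i\partial f\in P_1$.

The ring $\Delta_1$ is generated by $\Delta$, $z_1$, and the Witt coordinates $y_0,y_1,\dots$ of $y=(z_1^p-z_0^p)/E_1(z_0)$. These coordinates vanish on the diagonal, so $p^my_m\equiv\varphi^m(y)$ modulo $(z_1-z_0)^2$. The derivative of $y_m$ with respect to $z_1$ along the diagonal is therefore $pz^{p^{m+1}-1}/E_{m+1}$. Apply this derivation to $\partial f$.
\end{proof}

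\section{The large summands}\label{sec:growth}

In this section we prove Theorem \ref{thm:growth}. Implied constants are independent of $i$ and of the class in $\cK$, and $a\gtrsim b$ means $a\ge b-O(\log i)$. Put
\[r=n/e,\qquad r_m=r-m-\frac p{p-1}.\]

\subsection{A disc with holes}

We work on the Berkovich generic fiber of $W[[z]]$ over $\mathbb{C}_p$. This is a disjoint union of open unit discs, one for each embedding of $K_0$, and statements about connectedness or the origin refer to each disc separately. Frobenius acts on points, with $(\varphi h)(x)=h(\varphi x)$. Define functions
\[\rho=e\,v(z),\qquad t_m=v(E_m),\qquad g=r\rho-\sum_{m\ge0}\frac{t_m}{p^m},\qquad\lambda=t_0+\sum_{m\ge1}(t_m-1).\]
Then $g\circ\varphi=p(g+t_0)$, and $v(\Theta)=\lambda-t_0=\lambda\circ\varphi-1$.

Unless $p^m\rho=1$, we have $t_m=\min(1,p^m\rho)$. A point with $p^m\rho=1$ has $t_m=1+u$ for some $u\ge0$, and we say that it has \emph{type} $(m,u)$. At such a point
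\[g=p^{-m}(r_m-u),\qquad\lambda=\lambda_m+u,\qquad\text{where}\quad\lambda_m=1-m+\frac{1-p^{-m}}{p-1}.\]
For $m\ge1$, Frobenius sends type $(m,u)$ to type $(m-1,u)$. The zeros of $E_0$ are the embeddings $\tau\colon K\to\mathbb{C}_p$. Two of them lie in the same component of $\{t_0>1+u\}$ exactly when they agree on $K^u$; see \cite{Del} or \cite[\S3]{AS}.

Put
\[U=\{g\ge0\},\qquad X=\{g+t_0>0\},\qquad X_0=\varphi^{-1}(U)=\{g+t_0\ge0\}.\]
On the points where all $t_m\le1$, both $g/\rho$ and $\lambda$ are nondecreasing functions of $\rho$. So $U$ is a closed disc about $0$ with the open discs $\{t_m>1+r_m\}$ removed, for those $m$ with $r_m\ge0$. Its Shilov boundary, which we simply call its boundary, consists of the Gauss point of the outer disc and points of type $(m,r_m)$ with $r_m>0$. The set $X$ is a connected open neighborhood of $U$. For $m\ge1$, points of type $(m,u)$ lie in $X$ exactly when $u<r_{m-1}$.

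The basic weight function is $\nu=\lambda+\min(0,g)$. At type $(m,u)$ it takes the value
\[\nu_m(u)=\lambda_m+u+p^{-m}\min(0,r_m-u).\]
This is nondecreasing in $u$, and strictly increasing if $m\ge1$. When $r_0>0$, put
\[\beta(u)=M+\nu_M(u),\qquad\text{where}\quad M=\max(0,\lceil r_0-u\rceil).\]
For $u\ge r_0$ this equals $\beta_\infty:=1+r_0$. Summing the series that defines $\alpha$ gives
\begin{equation}\label{eq:alpha}
\beta_\infty-\beta(u)=\alpha(r-u).
\end{equation}

\subsection{Three estimates}

From now on, a \emph{cocycle} is a series $f$ as in Proposition \ref{prop:model}.

\begin{lem}\label{lem:bounds}
Elements of $P$ are analytic on $X$, with $v\ge i(\lambda-t_0)$. Elements of $N$ satisfy $v\ge i\nu$ on $X$. A cocycle satisfies $v(f')\ge i\nu-O(1)$ on $X$, and $v(f(0))\ge i$.
\end{lem}

\begin{proof}
We have $v(z^{nk}/Q_k)\ge k(g+t_0)$, so the first assertion follows from Lemma \ref{lem:basis}. For $h\in N$, apply it to $\varphi_ih$ as well. This gives $v(h)\ge i\lambda$ on $\{g>0\}$, hence on the boundary of $U$ by continuity, hence on $U$ because $E\Theta$ is invertible there.

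Now consider the affinoid $\{g\le0,\ g+t_0\ge\epsilon\}$. On it
\begin{equation}\label{eq:harm}
\lambda+g=r\rho+\sum_{m\ge1}\big((1-p^{-m})t_m-1\big)
\end{equation}
is a rational multiple of the valuation of a unit. Each boundary point has $g=0$ or $g+t_0=\epsilon$, so $v(h)\ge i(\lambda+g)-i\epsilon$ there. Apply the maximum principle and let $\epsilon\to0$.

The $t_m$ with $m\ge1$ are uniformly bounded on $X$. So Proposition \ref{prop:model}, applied to $f$ and $\varphi_if$, gives the same bounds for $f'$ up to $O(1)$, on $X$ and on the boundary of $U$. The same argument then applies. Finally, $f(0)-p^{-i}\varphi(f(0))\in W$.
\end{proof}

\begin{lem}\label{lem:mean}
Fix a connected affinoid $Y\subset X$. For every cocycle $f$ there is a constant $c$ with $v(f-c)\gtrsim i\min_Y\nu$ on $Y$.
\end{lem}

\begin{proof}
The affinoid $Y$ is a closed disc minus finitely many open discs. Take the Mittag-Leffler expansion $f=c+\sum_j\sum_{l\ge1}c_{jl}w_j^l$, with one coordinate $w_j$ of norm $1$ for each of these discs \cite[\S2.2]{FvdP}. The corresponding expansion of $f'$ is orthogonal, and all radii are less than $1$. So $v(c_{jl})\ge i\min_Y\nu-v(l)-O(1)$.

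Since $X$ is open, each of the series converges on a fixed slightly larger region, where its derivative has valuation at least $-O(i)$. So also $v(c_{jl})\ge\epsilon l-v(l)-O(i)$ for a fixed $\epsilon>0$. Use the first bound for $l$ up to a large multiple of $i$, and the second beyond.
\end{proof}

For small rational $\epsilon>0$, let $X_\epsilon$ be the component of $\{g+t_0\ge-\epsilon\}$ containing $0$. These are affinoid neighborhoods shrinking to $X_0$. The function $\Theta$ is invertible on them, and $g+t_0=-\epsilon$ on the boundary of $X_\epsilon$.

\begin{lem}\label{lem:converse}
Fix such an $\epsilon$. Suppose that $h\in K_0[[z]]$ is analytic on $X_\epsilon$, with $v(h)\ge-O(i)$ there, and that $v(h)\gtrsim i(\lambda-t_0)$ on the boundary of $X_0$. Then $p^{O(\log i)}h\in P$.
\end{lem}

\begin{proof}
Put $\bar h=h/\Theta^i$. Let $T_k$ be the truncation of $Q_k\bar h$ modulo $z^{nk}$, divided by $Q_k$. Then $T_0=0$ and $T_k\to\bar h$ in the $F$-adic topology. With $q_k=Q_{k+1}/Q_k$, Cauchy's formula for the truncations gives
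\[T_{k+1}-T_k=\frac{z^{nk}B_k(z)}{Q_{k+1}(z)},\qquad B_k(z)=\Res_{y=0}\ \frac{\bar h(y)Q_k(y)}{y^{n(k+1)}}\cdot\frac{q_k(z)y^n-q_k(y)z^n}{y-z}\,dy.\]
The last fraction lies in $W[y,z]$. On the boundary of $X_\epsilon$, including the case $\epsilon=0$, we have $v(Q_k/z^{nk})\ge\epsilon k-O(\log(k+2))$. Apply the residue theorem on $X_0$ and on $X_\epsilon$. The coefficients of $B_k$ then have valuation at least
\[\max\big(-O(\log i),\ \epsilon k-O(i)\big)-O(\log(k+2)).\]
The ideal $(z^n,q_k)$ of $W[z]$ contains $p^{nv(k+1)}$, so $p^{nv(k+1)}z^{nk}/Q_{k+1}\in\Delta$. Hence $p^{O(\log i)}(T_{k+1}-T_k)\in\Delta$, uniformly in $k$.
\end{proof}

\subsection{The upper bound}

A cocycle is nearly constant around each hole, and Frobenius determines all the constants from the value at $\varpi$.

\begin{lem}\label{lem:const}
Assume $r_0>0$. Fix $m\ge0$ and a rational $u\ge0$, with $u<r_{m-1}$ if $m\ge1$. Let $D$ be a component of $\{t_m\ge1+u\}$, with Gauss point $\zeta$, and let $a\in D$ be a zero of $E_m$. Then every cocycle satisfies
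\[v\big(f-p^{-im}f(\varphi^ma)\big)\gtrsim i\nu_m(u)\quad\text{at }\zeta.\]
\end{lem}

\begin{proof}
For $m=0$, apply Lemma \ref{lem:mean} to $D$. Let $m\ge1$. We have $\nu_m(r_{m-1})=\lambda_{m-1}+r_{m-1}-1>\nu_m(u)$, so we can choose a rational $u'\in(u,r_{m-1})$ with $\lambda_{m-1}+u'-1\ge\nu_m(u)$.

Let $\zeta'$ be the Gauss point of the component of $\{t_m\ge1+u'\}$ containing $a$. At $\zeta'$, Lemma \ref{lem:bounds} gives $v(f-\varphi_if)\ge i(\lambda_{m-1}+u'-1)$. The inductive hypothesis at $\varphi\zeta'$ gives $v(\varphi_if-p^{-im}f(\varphi^ma))\gtrsim i(\lambda_{m-1}+u'-1)$. So the required inequality holds at $\zeta'$. To pass to $\zeta$, apply Lemma \ref{lem:mean} to $\{x\in D: p^m\rho=1,\ t_m\le1+u'\}$, on which the minimum of $\nu$ is $\nu_m(u)$.
\end{proof}

\begin{prop}\label{prop:upper}
If $r_0\le0$, then $\cK$ is killed by $p^{O(\log i)}$. Suppose $r_0>0$, let $f$ be a cocycle, and put $c=f(\varpi)\in K$.
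\begin{enumerate}
\item We have $v(c)\gtrsim i\beta(0)$.
\item Fix a rational $u>0$. If $\tau,\tau'$ lie in one component of $\{t_0\ge1+u\}$, then $v(\tau c-\tau'c)\gtrsim i\beta(u)$.
\item If $v(c)\gtrsim i\beta_\infty$, then the class of $f$ is killed by $p^{O(\log i)}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $M=\lceil r_0\rceil$ and $Y=\{p^M\rho\ge1,\ \text{all }t_m\le1\}$. The minimum of $\nu$ on $Y$ is $\nu_M(0)\le1$, attained at the Gauss point $\zeta$ of $\{p^M\rho\ge1\}$. Since $v(f(0))\ge i$, Lemma \ref{lem:mean} gives $v(f)\gtrsim i\nu_M(0)$ at $\zeta$. Now apply Lemma \ref{lem:const} with $(m,u)=(M,0)$.

(2) Put $M=\max(0,\lceil r_0-u\rceil)$. A component of the preimage under $\varphi^M$ of the given disc maps onto it, so it contains zeros of $E_M$ above both $\tau$ and $\tau'$. Apply Lemma \ref{lem:const} to each of them and subtract.

(3) We claim that $v(f)\gtrsim i\lambda$ on the boundary of $U$. At the outer point, $\lambda$ attains its minimum on $U$, which is at most $1$. So the claim there follows from $v(f(0))\ge i$ and Lemma \ref{lem:mean} for $Y=U$. At a point of type $(m,r_m)$ it follows from Lemma \ref{lem:const}, because $\beta_\infty-m=1+r_m\ge\lambda_m+r_m$.

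Thus $v(\varphi_if)\gtrsim i(\lambda-t_0)$ on the boundary of $X_0$. On a neighborhood of $X_0$ we have $v(\varphi_if)\ge-O(i)$, again by Lemma \ref{lem:mean}. By Lemma \ref{lem:converse}, $p^{O(\log i)}\varphi_if\in P$. As $f-\varphi_if\in P$, we get $p^{O(\log i)}f\in N$.

If $r_0\le0$, the boundary of $U$ consists only of the outer point. The same argument then applies to every cocycle.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
Fix a rational $u$ with $0\le u<r_0$. If $c\in K^u$ and $v(c)\ge i\beta(u)$, then $p^{O(\log i)}c=f(\varpi)$ for some cocycle $f$.
\end{prop}

\begin{proof}
We may assume $v(c)\le i\beta(u)+1$. Put $M=\lceil r_0-u\rceil\ge1$, and fix $M'>M$ such that $t_j=1$ on $X_0$ for all $j>M'$. Since $K$ is \'etale over $K_0$, the element $c$ lifts canonically to $\hat c\in\varprojlim_w K_0[z]/E^w$. This is the locally constant function with value $\tau c$ near $\tau$.

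\emph{Construction.} For $0\le m\le M$ we choose a polynomial $\Pi_m=\prod_{j=0}^{M'}E_j^{w_j}$, as follows. If $m<M$, take all $w_j=i$. If $m=M$, take $w_0=\lceil ri\rceil$ and $w_j=i-\fl{i/p^j}$ for $j\ge1$. Let $f_m$ be the polynomial of degree less than $\deg\Pi_m$ with
\[f_m\equiv p^{-im}\varphi^m(\hat c)\bmod E_m^{w_m},\qquad f_m\equiv0\bmod E_j^{w_j}\quad(j\ne m).\]
Put $f=\sum_mf_m$. Then $f(\varpi)=c$.

By Hermite's interpolation formula, $f_m(z)$ is the sum over the zeros $a$ of $E_m$ of
\[p^{-im}c(\varphi^ma)\cdot\Res_{y=a}\frac{\Pi_m(y)-\Pi_m(z)}{y-z}\cdot\frac{dy}{\Pi_m(y)},\]
where $c(\tau)=\tau c$. Since $c\in K^u$, the first factor is constant on each open disc of $\{t_m>1+u\}$. The sum of the residues in such a disc is bounded by the norm of the form at the boundary point of the disc, which has type $(m,u)$. Let $\pi_m$ be the value of $v(\Pi_m)$ at that type. We obtain
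\[f_m\in p^{\gamma_m}W[z],\qquad\text{where}\quad\gamma_m=\fl{v(c)-im-\pi_m}.\]

We claim that
\begin{equation}\label{eq:Pi}
v(p^{\gamma_m}\Pi_m)\ge i\nu-O(1)\quad\text{at all points of $X_0$ with $\rho\le1$.}
\end{equation}
These points include the boundaries of $U$ and of $X_0$.

For $m<M$, the function $v(\Pi_m)-i\lambda$ is constant, so it suffices to show $\beta(u)\ge m+\lambda_m+u$. The right side increases with $m$. For $m=M-1$, the inequality follows from $r_M-u>-1$.

For $m=M$, formula \eqref{eq:harm} shows that, up to an additive constant,
\[v(\Pi_M)\ge i(\lambda+g)+ri(t_0-\rho),\]
with equality up to $O(1)$ at type $(M,u)$. There $t_0=\rho$ and $\lambda+g=\beta(u)-M$. Since $t_0\ge\rho$ wherever $\rho\le1$, and $\lambda+g\ge\nu$, the claim follows.

\emph{The coboundary condition.} Let $D$ be the $(p,E)$-complete $\delta$-ring $W[[z_0,z_1]]\{(z_1-z_0)/E(z_0)\}$. It is completely flat over $W[[z_0]]$ \cite[Proposition 3.13]{BS}, the ratio $E(z_1)/E(z_0)$ is a unit in it, and $\varphi(D)$ maps to $\Delta_1$. By \'etaleness, the two images of $\hat c$ agree in $D[1/p]/E^w$. So $\partial f_m$ is divisible in $D[1/p]$ by each $E_j^{w_j}$, and hence by $\Pi_m$. As $D/\Pi_m$ is $p$-torsion-free, $\partial f_m\in p^{\gamma_m}\Pi_mD$.

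By \eqref{eq:Pi} on the boundary of $U$ and Lemma \ref{lem:converse}, we have $p^{O(\log i)}\varphi_i(p^{\gamma_m}\Pi_m)\in P$. Therefore $p^{O(\log i)}\varphi_i\partial f\in P_1$.

\emph{The Frobenius condition.} Put $h=f-\varphi_if$, a polynomial of degree $O(i)$. The derivative $f_m'$ lies in $p^{\gamma_m}(\Pi_m/\prod_jE_j)W[z]$. So \eqref{eq:Pi} gives $v(h')\ge i(\lambda-t_0)-O(1)$ at each boundary point $\zeta$ of $X_0$. The degree bound shows that $h$ varies by a quantity of valuation $\gtrsim i(\lambda-t_0)(\zeta)$ on the closed disc with Gauss point $\zeta$.

If $\zeta$ is the outer point, this disc contains a zero of $E_1$. Otherwise $\zeta$ has type $(j,r_{j-1})$ with $j\ge1$, and the disc contains a zero of $E_j$. By construction $h$ vanishes at these zeros, unless $j=M+1$. In that case its value has valuation at least
\[i(\nu_M(u)-1)\ge i(\nu_M(r_M)-1)=i(\lambda-t_0)(\zeta).\]
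Lemma \ref{lem:converse} now gives $p^{O(\log i)}h\in P$. So $p^{O(\log i)}f$ is a cocycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
By Proposition \ref{prop:upper} we may assume $r_0>0$. By Lemma \ref{lem:bounds}, evaluation at $\varpi$ defines a homomorphism
\[\cK\to K/p^{\fl{i\beta_\infty}}\cO_K.\]
Its kernel is killed by $p^{O(\log i)}$, by Proposition \ref{prop:upper}(3).

Choose a $\Q_p$-basis $c_1,\dots,c_d$ of $K$ such that the $c_a$ with $u_a\le u$ span $K^u$ for every $u$. Let $\Lambda$ be the $\Z_p$-span of the elements $p^{\fl{i\beta(u_a)}}c_a$. The kernel of the maps $c\mapsto\tau c-\tau'c$ in Proposition \ref{prop:upper}(2) is spanned by the $c_a$ with $u_a<u$. So Proposition \ref{prop:upper}(1,2) shows that the image of $\cK$ lies in that of $p^{-O(\log i)}\Lambda$. By Proposition \ref{prop:lower}, it contains that of $p^{O(\log i)}\Lambda$.

Up to $O(\log i)$, the lengths of the summands of $\cK$ are therefore the numbers $i(\beta_\infty-\beta(u_a))$ and zeros. Now use \eqref{eq:alpha}.
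\end{proof}

\section{A differential equation for $\Z/4$}\label{sec:ode}

For the rest of the paper the ring is $\Z/4$. Here we replace the coboundary condition by an exact condition on the first derivative. Put
\[\xi=E=2-z,\qquad\theta=-\xi\frac{d}{dz},\qquad\eta=\frac{z^2}2,\qquad y=\frac{E_1}2=1-\eta.\]
Always writing $k=\fl{j/2}$, put $b_j=z^j\xi^{i-k}/k!$, and let $B$ be the span of the $b_j$. Then
\begin{equation}\label{eq:theta}
\theta b_j=d_jb_j-o_jb_{j-1},
\end{equation}
where $o_0=0$, $o_j=2$ for even $j>0$, and $o_j=2j$ for odd $j$.

Put $e_j=b_j/\xi^i$ and $w=z^2/\xi$. Then $e_{2k}=\gamma_k(w)$ is a divided power, $e_{2k+1}=z\gamma_k(w)$, and $z^2=(2-z)w$. So the $e_j$ span a ring. Its ideal $\m=(2,z,w)$ has basis the $e_j$ with $4\nmid j$ and the $2e_{4s}$. From $\eta=w-zw/2$ and $\eta^2=(2-2z+\eta)\gamma_2(w)$ we find $\eta\m\subset\m$ and
\begin{equation}\label{eq:eta}
\eta e_{4s}\equiv\tfrac12e_{4s+3},\qquad\eta^2e_{4s}\equiv\tfrac{s+1}2e_{4s+7},\qquad\eta^3e_{4s}\equiv0\pmod\m.
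\end{equation}
Hence the $e_j$ and the $\frac12e_{4s-1}$ span a ring $S$ that contains $y^{\pm1}$ and has $\m$ as an ideal. By \eqref{eq:theta}, $\theta$ preserves $\xi^iS$ and $\xi^i\m$, and acts on their quotient as multiplication by $i$.

Let $A=\varphi_i^{-1}(P)$. By Lemma \ref{lem:basis} it has basis $z^j\xi^{i-k}\Theta^i/Q_k$, and
\[P=\varphi_i(A)\oplus z\varphi_i(A),\qquad N+F^{2i}=A+F^{2i}.\]
Since $E_m/2\in1+\m$ for $m\ge2$, comparison of leading terms gives
\begin{equation}\label{eq:A}
A=\xi^i\m+\sum_{s\ge0}\Z_2\,y^{i-s}b_{4s}.
\end{equation}
Put $\Omega=A$ if $i$ is odd, and $\Omega=y^{-1}A$ if $i$ is even. In both cases $\theta A\subset\Omega$.

\begin{lem}\label{lem:inv}
If $\theta f\in\Omega$, then $\partial\varphi_if\in P_1$.
\end{lem}

\begin{proof}
Regard series in $z$ as series in $z_0$. Put $u=\xi(z_1)/\xi(z_0)$ and $L=\log u$, and let $D$ be the closed $\delta$-subring of $\Q_2[[z_0,z_1]]$ generated by $z_0$, $w$ and $u$. Then $\varphi(D)\subset\Delta_1$, so it suffices to show $\partial f\in AD$. The computation of Lemma \ref{lem:basis} shows that $D$ contains each $z^j/(\xi^kQ_k)$. So $\m\subset D$, by \eqref{eq:A} for $i=0$.

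Taylor's formula reads $\partial f=\sum_{a\ge1}\theta^af\cdot\gamma_a(L)$. Let $C=\prod_{a\ge0}S\gamma_a(L)$, with divided power ideal $C^+=\prod_{a\ge1}S\gamma_a(L)$. We have $\varphi(L)=\partial\log y$ and $\theta\log y=2(z-\eta)/y$. Since $\theta S\subset\m$, the element
\[\ell=\tfrac12\varphi(L)-L=\tfrac12\log\big(1+2\delta(u)/u^2\big)\]
lies in $D\cap C^+$ and is congruent to $L/y$ modulo $\m C$.

The formulas $\varphi(w)=2\eta^2/y$ and $\varphi(\eta)=2\eta^2$ give $\varphi(S)\subset S$, and so $\varphi(C^+)\subset2C^+$. Thus $C^+$ is stable under $\delta$, and all $\delta^a(\ell)$ lie in $D\cap C^+$. At $z_0=0$, the series $\delta^a(\ell)$ has the same leading term as $\gamma_{2^a}(L)$, up to a unit. By Nakayama's lemma, the monomials in the $\delta^a(\ell)$ span $C$ over $S$. Therefore $\m C\subset D$.

If $i$ is even, then $\theta^af\in\xi^i\m$ for $a\ge2$. So $\partial f\equiv(y\theta f)\ell$ modulo $\xi^i\m C$, and $y\theta f\in A$. If $i$ is odd, we may subtract the element $\theta f\in A$ from $f$. After this, $\theta^af\in\xi^i\m$ for all $a\ge1$.
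\end{proof}

For $1\le a\le b$ define
\[G[a,b)=\{f\in F^a/F^b:\ \theta f\in\Omega+F^{b-1}\}\big/(A\cap F^a).\]
By \eqref{eq:theta} this group has order $2^{b-a}$, and it is the kernel of the projection $G[1,b)\to G[1,a)$. Let $\Psi(\sum f_jz^j)=2^i\sum f_{2m}z^m$. This is a left inverse of $\varphi_i$, and $\Psi(P)=A$.

\begin{prop}\label{prop:ode}
We have $\cK\cong\ker\big(\pr-\Psi\colon G[1,2i)\to G[1,i)\big)$, where $\pr$ is the projection.
\end{prop}

\begin{proof}
Let $\tilde A=\{f\in F^1:\theta f\in\Omega\}$. We first claim:
\begin{equation}\label{eq:claim}
\text{if $f\in F^1$ and $\partial f\in P_1+F^b$, then } f\in P+\varphi_i(\tilde A)+F^b.
\end{equation}
Let $cz^j$ be the leading term of $f$, with $j<b$. Then $c(z_1^j-z_0^j)\in\mathrm{gr}\,\Delta_1$, and differentiating gives $cj\fl{(j-1)/2}!\in\Z_2$. So $cz^j$ is the leading term of an element of $P$ if $j$ is odd, and of $\varphi_i(\tilde A)$ if $j$ is even. By Lemma \ref{lem:inv} we may subtract this element and continue.

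Now let $J$ be the group of $f\in F^1/F^{2i}$ with $\partial f\in N_1+F^{2i}$, modulo $N\cap F^1$. It is $H^1$ of the subquotient $F^1/F^{2i}$ of $N_\bullet$. The cohomology of each graded piece is $\Z/2$ in degree $1$ \cite[\S3]{Sul}, so $J$ has order $2^{2i-1}$. Applying \eqref{eq:claim} to $\varphi_if$ shows $J\subset G[1,2i)$, and the orders agree.

By Recollection \ref{rec}(1), $\cK$ consists of the $f\in J$ with $f-\varphi_if\in P+F^{2i}$. By \eqref{eq:claim}, the odd part of any $f\in J$ already lies in $P+F^{2i}$, and $\Psi f\in G[1,i)$. The condition on the even part is $\Psi f-f\in A+F^i$.
\end{proof}

\section{The computation}\label{sec:compute}

We now prove Theorem \ref{thm:Z4}. Write
\[f=\sum x_jb_j,\qquad\theta f=\sum R_jb_j,\qquad\text{so that}\quad R_j=d_jx_j-o_{j+1}x_{j+1}.\]
If $\theta f\in\Omega$, then $R_j\in\Z_2$ for $j\not\equiv3\bmod4$, and always $2R_j\in\Z_2$.

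\subsection{The Frobenius}

We first show that $\Psi$ is very small.

\begin{lem}\label{lem:psi}
Let $f\in G[1,2i)$. Then $\Psi f\in G[i-2,i)$. It vanishes if $R_j=0$ for all $j\ge2i-17$, and for odd $i$ it vanishes if $R_j=0$ for all $j\ge2i-13$. Moreover:
\begin{enumerate}
\item if $i\equiv1\bmod4$, then $\Psi f$ is a unit multiple of $(i-1)!\,f_{2i-2}\,b_{i-1}$, and has order at most $2$;
\item if $i\equiv2\bmod4$, then $\Psi f=(\frac12R_{2i-8}+R_{2i-9})(b_{i-2}+cb_{i-1})+\frac12R_{2i-4}b_{i-1}$ for some $c\in\Z_2$;
\item if $i\equiv4\bmod8$, then $\Psi f\equiv\frac12R_{2i-8}b_{i-2}$ modulo $F^{i-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a\ge1$ and $m=i-a$, put $\kappa_a=2\,m!\,f_{2m}$ and $\omega_a=2^iz^m/m!$. Then $\Psi f=\frac12\sum_a\kappa_a\omega_a$. Expanding $f'=-\theta f/\xi$ gives
\begin{equation}\label{eq:kappa}
\kappa_a=\sum_{t=0}^{a}\frac{(m-1)!}{(m-1-t)!}\,2^{a-1-t}\Big(\binom{a+t}{2t+1}R_{2m-2-2t}-2\binom{a+t}{2t}R_{2m-1-2t}\Big).
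\end{equation}
The coefficient of $b_j$ in a series $h$ is the residue at $0$ of $h\,dz/(zb_j)$ for odd $j$, and of $2h\,dz/(z\xi b_j)$ for even $j$, as one checks on the basis. So, up to units, the coefficient of $b_{m+l}$ in $\omega_a$ is
\begin{equation}\label{eq:omega}
\frac{(m+l)!}{m!\,2^l}\binom{a+\fl{(m+l)/2}}{l}.
\end{equation}
Only $0\le l<a$ matters modulo $F^i$.

Let $s(t)$ be the binary digit sum of $t$, so that $v(t!)=t-s(t)$. Then \eqref{eq:omega} has valuation at least $-s(l)$. For $t<a$, the $t$th term of \eqref{eq:kappa} has valuation at least $v((m-1)!/(m-1-t)!)+a-1-t$, which is at least $a-1-s(t)$. The term $t=a$ obeys the bound for $t=a-1$: if its $R_j$ is not an integer, then $i$ and $m-a$ are even.

It follows that $v(\kappa_a)\ge a-1-\fl{\log_2a}$. We also have $v(\kappa_5)\ge3$, since for $a=5$ and $t=3$ the binomials are $8$ and $28$. So for $a\ge5$ all coefficients of $\frac12\kappa_a\omega_a$ with $l<a$ are integers, and those with $l\le a-4$ are even. By \eqref{eq:eta} and \eqref{eq:A}, these terms lie in $A+F^i$.

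For $a\le4$, formula \eqref{eq:kappa} gives:
\begin{itemize}
\item $\kappa_1=R_{2i-4}-2R_{2i-3}-(i-2)R_{2i-5}$;
\item $\kappa_2$ is even for odd $i$, and $\kappa_2\equiv R_{2i-8}+(i-4)R_{2i-9}\bmod2$ for even $i$;
\item $\kappa_3$ is even, and divisible by $4$ if $i\equiv0,1\bmod4$;
\item $\kappa_4$ is even, and divisible by $4$ if $4\nmid i$.
\end{itemize}
Modulo $F^i$, formula \eqref{eq:omega} gives:
\begin{itemize}
\item $\omega_1$ is a unit multiple of $b_{i-1}$, and $\omega_2\in B$ if $4\nmid i$;
\item $\omega_3\in\frac12B\cap(B+F^{i-2})$, and $\omega_3\in B$ if $i\equiv2\bmod4$;
\item $\omega_4\in\frac12B$ if $4\nmid i$; if $4\mid i$ then $\omega_4\in B+F^{i-2}$, and if $i\equiv4\bmod8$ then $\omega_4\in B+F^{i-1}$.
\end{itemize}
Finally, $B\cap F^{i-4}$ lies in $A+F^{i-1}$, and in $A+F^i$ if $4\nmid i$. Since $\kappa_a$ involves only the $R_j$ with $j\ge2i-4a-1$, all the assertions follow.
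\end{proof}

Put $H=G[i-2,2i)$ and $\Gamma=G[i-2,i)$. By the lemma,
\[\cK=\ker(\pr-\Psi\colon H\to\Gamma),\]
and $\Gamma$ has order $4$. A finite abelian $2$-group is determined by the orders of its $2^c$-torsion subgroups. So it remains to find $H$ and the orders of the groups $(\pr-\Psi)(H[2^c])$.

If $A$ and $\Omega$ are both replaced by $B$, then $G[a,2i)$ becomes the group of solutions in $\Q_2/\Z_2$ of $o_ax_a=0$ and $d_jx_j=o_{j+1}x_{j+1}$. After rescaling by units, this is the Pontryagin dual of $C_i(a)$.

\subsection{Removing the twist}

\begin{lem}\label{lem:untwist}
We have $G[i,2i)\cong C_i$ if $i$ is odd or $8\mid i$, and $H\cong C_i(i-2)$ if $i\equiv4\bmod8$.
\end{lem}

\begin{proof}
Let $i$ be odd. The quotients $\xi^iS/A$ and $\xi^iS/B$ are spanned by the elements $\frac12b_{4s-1}$, and $\theta$ is the identity on them. The same elements occur in $F^i/F^{2i}$ and in $F^{i-1}/F^{2i-1}$. So $A$, $\xi^iS$ and $B$ all give the same group.

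For even $i=2h$ we use the following coordinates, which will also be needed below. The $d_j$ with $j\equiv1,2\bmod4$ are odd, so we may choose representatives with $R_j=0$ for those $j$ in the range of our variables. Put $X_s=x_{4s}$, $Y_s=2x_{4s-1}$, $U_s=\frac12R_{4s}$ and $V_s=R_{4s-1}$. For certain units $\epsilon_s$,
\begin{equation}\label{eq:UV}
U_s=(h-s)X_s+2\epsilon_sY_{s+1},\qquad V_s=(h+s)Y_s-2X_s\qquad(s<h).
\end{equation}
By \eqref{eq:eta} and \eqref{eq:A}, there are $c_s,c_s'\in\{0,1\}$ for which $f\in A$ means
\begin{equation}\label{eq:condA}
X_s\in\Z_2,\qquad Y_s\in2\Z_2\ \ (s\text{ odd}),\qquad Y_s\equiv X_{s-1}+c_sX_{s-2}\bmod2\ \ (s\text{ even}),
\end{equation}
and $\theta f\in\Omega$ means $2U_s\in\Z_2$ together with, modulo $\Z_2$,
\begin{equation}\label{eq:condO}
V_s\equiv U_{s-1}\ \ (s\text{ odd}),\qquad V_s\equiv c_s'U_{s-2}\ \ (s\text{ even}).
\end{equation}
For $B$, the right sides of these congruences are zero.

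Now let $h$ be even. We consider more generally conditions $V_t\equiv\sigma_t$ and $Y_t\equiv\sum_{s<t}c_{st}X_s$. Here $\sigma_t$ is an integral combination of the $U_s$ with $s<t$ even, and $c_{st}=0$ for odd $t$. We remove the right sides by invertible substitutions, in order of increasing $t$.

First we remove the $\sigma_t$. If $t$ is odd, replace $Y_t$ by $Y_t-\sigma_t/(h+t)$. On $A$ the element $\sigma_t$ is even, so $A$ is preserved, and $U_{t-1}$ changes by a multiple of $2\sigma_t$. If $t$ is even, replace $X_t$ by $X_t+\sigma_t/2$. Then $U_t$ changes by an integer multiple of $\sigma_t$. On $A$, the element $\sigma_t/2$ is congruent modulo $2$ to a combination of earlier $X_s$. In both cases the condition on $V_t$ becomes $V_t\in\Z_2$, and the other conditions keep their form.

Next, for even $t$, replace $Y_t$ by $Y_t-\tau$, where
\[\tau=\sum_{s\text{ odd}}c_{st}U_s+\tfrac12\sum_{s\text{ even}}c_{st}V_s.\]
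On $A$ we have $\tau\equiv\sum c_{st}X_s\bmod2$, since the earlier $Y_s$ are by now even. So the condition on $Y_t$ becomes $Y_t\in2\Z_2$. Only $V_t$ and $U_{t-1}$ change, by multiples of $2\tau$. This is a unimodular change of the coordinates $2U_s,V_s$.

No substitution affects the variables with $s\le i/4$. So the boundary conditions that define $G[i,2i)$ and $H$ are preserved.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Z4}}

The odd part of $K_{2i-1}(\Z/4)$ is that of $K_{2i-1}(\F_2)$, so we must show $\cK\cong T_i$. When $i\not\equiv2\bmod4$ we assume $i\ge17$, the smaller cases being given by \cite[Figure 1]{AKNann}.

\medskip\noindent\emph{The case that $i$ is odd or $8\mid i$.}
It suffices to show that
\begin{equation}\label{eq:crit}
\Psi(H[2^c])\subset\pr\big(H[2^c]\cap\ker\Psi\big)\qquad\text{for all }c.
\end{equation}
Indeed, $\pr-\Psi$ and $\pr$ then have the same image on each $H[2^c]$. So $\cK\cong\ker\pr=G[i,2i)$, and Lemma \ref{lem:untwist} applies. All the lifts below lie in $\ker\Psi$ by the vanishing criterion of Lemma \ref{lem:psi}.

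If $i\equiv3\bmod4$, then $\Gamma$ is generated by $\frac12b_{i-1}$ and $\frac12b_{i-2}$. They lift to elements of order $2$ in $H$, namely $\frac12b_{i-1}$ and $\frac12(b_{i-2}+cb_i+c'b_{i+4})$ for suitable $c,c'\in\{0,1\}$.

If $8\mid i$, then $\Gamma\cong\Z/4$ is generated by $\frac12b_{i-2}+(d_{i-2}/2o_{i-1})b_{i-1}$. The same formula defines an element of order $4$ in $H$, because $4\mid d_{i-1}$.

If $i\equiv1\bmod4$, then $\Psi(H)$ is contained in the subgroup generated by $\frac12b_{i-1}$. This element lifts to $H[4]$: take $x_{i-1}=\frac12$ and solve $R_{i-1}=R_i=0$ for $x_i$ and $x_{i+1}$. The remaining coefficient $R_{i+1}$ is an integer because $8\mid d_id_{i+1}$. Moreover
\[(i-1)!\,f_{2i-2}=2x_{2i-2}-4(i-1)x_{2i-3}+(i-1)x_{2i-4}-(i-1)(i-2)x_{2i-5}\]
is an integer on $\frac12\xi^iS$, so $\Psi(H[2])=0$. This proves \eqref{eq:crit} in all three cases.

\medskip\noindent\emph{The case $i\equiv4\bmod8$.}
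Put $h=i/2$ and $s_0=i/4$. The element $\frac12b_{i-1}$ of $H[2]$ lies in $\ker\Psi$. Modulo its image, $\pr-\Psi$ is the character $x_{i-2}-U_{h-2}$, and $x_{i-2}$ is a unit multiple of $Y_{s_0}$.

This character vanishes on $H[4]$. Indeed, there \eqref{eq:UV}--\eqref{eq:condO} give $X_s,Y_s\in\frac12\Z_2$ for odd $s$. By induction on even $s$ they then give $Y_s\in\frac12\Z_2$, $V_s\in\Z_2$, $X_s\in\frac12\Z_2$ and $U_s\in\Z_2$, in this order. Finally $V_{s_0}\in\Z_2$ forces $Y_{s_0}\in\Z_2$.

The character does not vanish on $H[8]$. To see this, take $X_{h-2}=\frac14$, $Y_{h-2}=1/(4(h-1))$, $Y_{h-1}=\frac12$, and all other coordinates zero.

So $(\pr-\Psi)(H[2^c])$ has order $2$ for $c=1,2$ and order $4$ for $c\ge3$. This says that $\cK\oplus\Z/2\oplus\Z/8\cong H\oplus\Z/4$, and Lemma \ref{lem:untwist} applies.

\medskip\noindent\emph{The case $i\equiv2\bmod4$, $i\ge6$.}
Now $h=i/2=2s_0+1$ is odd. The group $H$ is described by \eqref{eq:UV}--\eqref{eq:condO}, with $Y_{s_0}$ and all earlier variables equal to zero.

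For even $s$, the numbers $h\pm s$ are odd, so we may use $U_s,V_s$ as coordinates in place of $X_s,Y_s$. For odd $s$, replace $X_s$ by $X_s-V_{s+1}+c_{s+1}U_{s-1}$. Then \eqref{eq:condA} says that $X_s,Y_s$ are even for odd $s$, and that $U_s,V_s$ are integers for even $s$. Modulo integers, the equations for odd $s<h$ become
\begin{equation}\label{eq:odd}
V_s\equiv(h+s)Y_s-2X_s,\qquad U_s\equiv(h-s)X_s+8\epsilon_s'Y_{s+2},
\end{equation}
with units $\epsilon'_s$. By \eqref{eq:condO}, the coordinates with even index are determined by the others, except for $U_{h-1}$.

So $H$ is the sum of two groups. The first is $\Z/2$, generated by $U_{h-1}=\frac12$. The second consists of the families $(X_s,Y_s)$ in $\Q_2/2\Z_2$, for odd $s$, on which the expressions \eqref{eq:odd} lie in $\frac12\Z_2$ and $V_{s_0}\in\Z_2$. The last condition reads $4Y_{s_0+1}\in\Z_2$ if $s_0$ is even, and $2X_{s_0}\in\Z_2$ if $s_0$ is odd.

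Compare this with the equations for the dual of $C_h$, after eliminating the variables whose $d_j$ is odd. Up to units, our equations for $(X_s/2,Y_s/2)$ are four times those, with the extra variable $X_{s_0}$ when $s_0$ is odd. All coefficients in those equations are even. Hence
\[H\cong\Z/2\oplus C_h^+\quad(s_0\text{ even}),\qquad\qquad H\cong\Z/2\oplus\Z/4\oplus C_h^+\quad(s_0\text{ odd}).\]

By Lemma \ref{lem:psi}(2), $\pr-\Psi$ sends the element $\frac12b_{2i-4}$ of $H[2]$ to $\frac12b_{i-1}$. Modulo this image, it is the character $x_{i-2}-(U_{h-2}+V_{h-2})$. By \eqref{eq:odd} the second term is $(2h-2)Y_{h-2}+8\epsilon'_{h-2}Y_h$, which vanishes on $H[8]$.

If $s_0$ is odd, then $x_{i-2}\equiv X_{s_0}$, which is zero on $H[2]$ and nonzero on $H[4]$. So $\cK\oplus\Z/4\cong H$, that is, $\cK\cong\Z/2\oplus C_h^+$.

If $s_0$ is even, then $x_{i-2}\equiv U_{s_0}+2Y_{s_0+1}\equiv V_{s_0+1}+2Y_{s_0+1}$ modulo $\Z_2$. This is zero on $H[4]$, and nonzero on the element $X_{s_0+1}=\frac14$ of $H[8]$. So $\cK\oplus\Z/8\cong C_h^+\oplus\Z/4$. \qed

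\begin{thebibliography}{AKN22}

\bibitem[AS02]{AS} A. Abbes and T. Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. 124 (2002), 879--920.

\bibitem[Ang11]{Ang} V. Angeltveit, \emph{On the algebraic $K$-theory of Witt vectors of finite length}, arXiv:1101.1866.

\bibitem[AKN22]{AKNann} B. Antieau, A. Krause and T. Nikolaus, \emph{On the $K$-theory of $\Z/p^n$ -- announcement}, arXiv:2204.03420.

\bibitem[AKN24]{AKN} B. Antieau, A. Krause and T. Nikolaus, \emph{On the $K$-theory of $\Z/p^n$}, arXiv:2405.04329.

\bibitem[BL22]{APC} B. Bhatt and J. Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem[BMS19]{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019), 199--310.

\bibitem[BS22]{BS} B. Bhatt and P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022), 1135--1275.

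\bibitem[Bru01]{Brun} M. Brun, \emph{Filtered topological cyclic homology and relative $K$-theory of nilpotent ideals}, Algebr. Geom. Topol. 1 (2001), 201--230.

\bibitem[Del84]{Del} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 119--157.

\bibitem[DS75]{DS} R. K. Dennis and M. R. Stein, \emph{$K_2$ of discrete valuation rings}, Adv. Math. 18 (1975), 182--238.

\bibitem[FvdP04]{FvdP} J. Fresnel and M. van der Put, \emph{Rigid analytic geometry and its applications}, Birkh\"auser, 2004.

\bibitem[Ger73]{Ger} S. M. Gersten, \emph{Problems about higher $K$-functors}, in Algebraic $K$-theory I, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[HLS24]{HLS} J. Hahn, I. Levy and A. Senger, \emph{Crystallinity for syntomic cohomology, \'etale cohomology, and algebraic $K$-theory}, arXiv:2409.20543.

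\bibitem[HM97]{HM} L. Hesselholt and I. Madsen, \emph{Cyclic polytopes and $K$-theory of truncated polynomial algebras}, Invent. Math. 130 (1997), 73--97.

\bibitem[KS24]{KS} A. Krause and A. Senger, \emph{Exact bounds for even vanishing of $K_*(\Z/p^n)$}, arXiv:2409.20523.

\bibitem[LW22]{LW} R. Liu and G. Wang, \emph{Topological cyclic homology of local fields}, Invent. Math. 230 (2022), 851--932.

\bibitem[Qui72]{Qui} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972), 552--586.

\bibitem[Sul21]{Sul} Y. J. F. Sulyma, \emph{Floor, ceiling, slopes, and $K$-theory}, arXiv:2110.04978.

\end{thebibliography}

\end{document}
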